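\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,a4wide}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\DeclareMathOperator{\proj}{proj}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Cc}{\mathscr C_1}
\newcommand{\Cr}{\mathscr C_{\mathrm{sph}}}
\newcommand{\bF}{\partial_F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
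\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}

\begin{document}
\title[Hyperfiniteness of boundary actions]{Hyperfiniteness of boundary actions on buildings and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a countable group acting properly on the product of a symmetric space $M$ of non-compact type and a building $X$ of arbitrary type and bounded thickness. We prove that the orbit equivalence relation of $\Gamma$ on the product of the Furstenberg boundary of $M$ and the combinatorial compactification of $X$ is Borel hyperfinite. Neither cocompactness nor freeness is assumed. In particular, the action of $\SL_n(\Z)$ on the complete flags of $\R^n$ is hyperfinite, and so is the action on $G/P$ of any discrete subgroup of a semisimple group $G$ over a local field. This extends to higher rank a theorem of T.~Marquis and M.~Sabok on hyperbolic groups.
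\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Two irrational numbers lie in the same orbit of $\GL_2(\Z)$ exactly when their continued fractions have a common tail. It follows that the orbit equivalence relation of this group on the projective line is \textbf{hyperfinite}, \emph{i.e.} it is an increasing union of Borel equivalence relations with finite classes (see \cite{DJK} and \cite{JKL}).

The projective line is the simplest instance of the \textbf{Furstenberg boundary} $\bF M=G/P$ of a symmetric space $M$; here $G=\Isom(M)^\circ$ and $P$ is a minimal parabolic subgroup. A discrete subgroup of $G$ acts amenably on $\bF M$, see \cite{Zim}. By the Connes--Feldman--Weiss theorem \cite{CFW}, its orbit relation becomes hyperfinite after discarding a null set for any given measure. Whether the null set is needed is another matter. It is a basic open problem whether every amenable countable Borel equivalence relation is hyperfinite \cite{JKL}, and boundary actions are among its main test cases. To our knowledge the answer was not known for $\SL_3(\Z)$ acting on the flags of $\R^3$.

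The same question arises for a building $X$. P.-E.~Caprace and J.~L\'ecureux \cite{CL} attached to $X$ its \textbf{combinatorial compactification} $\Cr(X)$. A proper action on a locally finite building induces an amenable action on that space \cite{Lec}. The purpose of this paper is to answer the question for symmetric spaces, for buildings, and for their products (see Section~\ref{sec:boundary}).

\begin{thmintro}\label{thm:A}
Let $M$ be a symmetric space of non-compact type and $X$ be a building of finite rank whose panels have bounded cardinality. Let $\Gamma$ be a countable group acting on $M$ by isometries and on $X$ by automorphisms, so that the action on $M\times X$ is proper. Then the orbit equivalence relation of $\Gamma$ on $\bF M\times\Cr(X)$ is hyperfinite.

The same holds for every standard Borel $\Gamma$-space admitting an equivariant Borel map to $\bF M\times\Cr(X)$.
\end{thmintro}

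Either factor may be omitted. The theorem applies for instance to lattices of exotic Euclidean buildings and to Kac--Moody groups over finite fields. In the classical case it takes the following form.

\begin{thmintro}\label{thm:B}
Let $G=\mathbf G_1(k_1)\times\dots\times\mathbf G_m(k_m)$, where each $\mathbf G_i$ is a connected semisimple group over a local field $k_i$, Archimedean or not. Let $P<G$ be a product of minimal parabolic subgroups. Then every discrete subgroup of $G$ induces a hyperfinite equivalence relation on $G/P$.

In particular, the action of $\SL_n(\Z)$ on the complete flags of $\R^n$ is hyperfinite for all $n$.
\end{thmintro}

Most earlier results concern negative curvature. After the case of cubulated hyperbolic groups \cite{HSS}, Marquis \cite{Mar} treated hyperbolic buildings by means of the sectors of \cite{CL}. Marquis and Sabok \cite{MS} then settled the case of all hyperbolic groups, and P.~Naryshkin and A.~Vaccaro \cite{NV} gave another proof through Borel asymptotic dimension; see \cite{KM} for recent developments. Beyond negative curvature, K.~Oyakawa has studied Roller boundaries of virtually special groups \cite{Oya1} and of products of trees \cite{Oya2}. F.~Shinko, F.~Weilacher and J.~Yu \cite{SWY} proved that bounded-to-one actions of finitely generated commutative monoids are hyperfinite. Their theorem is suited to cocompact lattices acting on the chambers at infinity of a Euclidean building, and we regard that special case as essentially known. We know of no previous result covering lattices in simple Lie groups of higher rank, or buildings of general type.

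Our method also contributes to the question of B.~Weiss \cite{Wei} whether all Borel actions of countable amenable groups are hyperfinite (see the Appendix).

\begin{thmintro}\label{thm:C}
Let $k$ be a field which is either of positive characteristic or algebraic over $\mathbb Q$. Every Borel action of a finitely generated amenable subgroup of $\GL_n(k)$ is hyperfinite.
\end{thmintro}

This includes all actions of the groups $(\Z/p\Z)\wr\Z^d$ with $p$ prime. C.~Conley, S.~Jackson, A.~Marks, B.~Seward and R.~Tucker-Drob \cite{CJMST} had treated all actions of polycyclic groups, and free actions of a class of solvable groups containing $BS(1,2)$ and $(\Z/2\Z)\wr\Z$. Weiss' question and the general problem on amenable relations are not settled here.

\medskip
The idea we borrow from \cite{CL} is that the \textbf{combinatorial sectors} pointing to a given boundary point form a filtering family. We make this quantitative, and deduce that a chamber at infinity provides a \textbf{height function} with values in some $\Z^k$ such that a gallery whose height varies by at most $L$ has diameter $O(L)$ (Proposition~\ref{prop:control}). In a symmetric space the height is the Iwasawa cocycle, and its level sets are nilpotent groups.

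In both cases, the problem is to cut the orbits along the height in a Borel way. Every point sees a coloured configuration in $\R^k$, which is reliable up to distance about $L$ and uses about $e^{CL}$ colours. A net can be extracted from such a configuration by looking only $(\log L)^{O(1)}$ far. Nearby points therefore extract the same net, up to a bounded number of variants caused by the nilpotent directions. We conclude with the theory of Borel asymptotic dimension of \cite{CJMST}. The use of distributed algorithms for Borel constructions follows A.~Bernshteyn \cite{Ber}; other borrowed arguments are credited where they occur.

\medskip
Section~\ref{sec:heights} constructs the height function of a building. Section~\ref{sec:tools} collects the tools from Borel combinatorics. These are used in Section~\ref{sec:criterion} to prove a criterion for hyperfiniteness that does not refer to any geometry. Section~\ref{sec:boundary} deduces Theorems~\ref{thm:A} and~\ref{thm:B} from it, and the Appendix deduces Theorem~\ref{thm:C}.

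\section{Heights in buildings}\label{sec:heights}

\subsection{Preliminaries}
Let $X$ be a building of type $(W,S)$, with $S$ finite and with panels of bounded cardinality. We write $d$ for the gallery distance and $\delta$ for the Weyl distance, and refer to \cite{AB} for basic facts. Spherical residues are viewed as simplices. The group $W$ is itself a thin building. For $u,w\in W$, let $[u,w]$ be the set of elements lying on a minimal gallery from $u$ to $w$. Thus $v\in[u,w]$ if and only if every wall separating $v$ from $w$ also separates $u$ from $w$.

A spherical residue $R$ defines a function $\sigma\mapsto\proj_\sigma(R)$ on the set of spherical residues. The space $\Cr(X)$ is the closure of the set of these functions under pointwise convergence; it is compact and metrisable. The closure of the set of chambers is denoted by $\Cc(X)$. A point of $\Cc(X)$ takes chambers as values and is determined by its values on panels.

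If $R_n\to\xi$ and $x$ is a spherical residue, the \textbf{sector} based at $x$ and pointing to $\xi$ is
$$Q(x,\xi)=\bigcup_{k}\bigcap_{n\geq k}\Conv(x,R_n).$$

\begin{theorem}[{\cite[\S2]{CL}}]\label{thm:CL}
The set $Q(x,\xi)$ does not depend on the sequence $(R_n)$, and it contains $\xi(x)$. Any finite number of sectors pointing to $\xi$ contain a common sector pointing to $\xi$.
\end{theorem}

\subsection{A linear bound for the filtering property}

\begin{proposition}\label{prop:linear}
There is a constant $C_1$ such that for all $u_0,w\in W$ and all integers $j\geq1$, some $v\in W$ with $d(u_0,v)\leq C_1j$ belongs to $[u,w]$ for every $u$ with $d(u_0,u)\leq j$.
\end{proposition}

A wall is called \textbf{elementary} for $u$ if no other wall separates it from $u$. By a theorem of B.~Brink and R.~Howlett \cite{BH}, only finitely many walls are elementary for a given $u$. The proposition will follow by iterating the next lemma, of which a sharper form is due to D.~Osajda and P.~Przytycki \cite{OP}.

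\begin{lemma}\label{lem:step}
There is a constant $C_1$ such that for all $u,w\in W$, some $v\in[u,w]$ with $d(u,v)\leq C_1$ is not separated from $w$ by any wall that is elementary for $u$.
\end{lemma}

\begin{proof}
We may assume $u=1$. If the lemma fails, there are $w_n\in W$ for which no $v$ of length at most $n$ is suitable. After extraction, $(w_n)$ converges to some $\xi\in\Cc(W)$, and the finite set $\mathcal E$ of elementary walls separating $1$ from $w_n$ does not depend on $n$. For $H\in\mathcal E$, pick $y_H\in W$ separated from $1$ by $H$.

By Theorem~\ref{thm:CL}, the sectors $Q(1,\xi)$ and $Q(y_H,\xi)$, $H\in\mathcal E$, have a common chamber $v$. For large $n$ we have $v\in[1,w_n]$ and $v\in[y_H,w_n]$ for all $H\in\mathcal E$. Hence a wall separating $v$ from $w_n$ separates $1$ from $w_n$ and is not in $\mathcal E$. So $v$ is suitable for all large $n$, a contradiction.
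\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Set $v_0=u_0$, and let $v_{i+1}$ be given by Lemma~\ref{lem:step} for the pair $(v_i,w)$. The $v_i$ lie in this order on a minimal gallery from $u_0$ to $w$, and $v=v_j$ satisfies $d(u_0,v)\leq C_1j$. For a wall $H$, write $H^+$ for the side containing $w$.

Let $H_0$ be a wall separating $v_j$ from $w$. It is not elementary for $v_{j-1}$, so some wall $H_1$ separates it from $v_{j-1}$. Since $v_{j-1}\notin H_0^+$, we obtain $H_0^+\subsetneq H_1^+$ and $v_{j-1}\notin H_1^+$. Repeating this yields
$$H_0^+\subsetneq H_1^+\subsetneq\dots\subsetneq H_j^+\qquad\text{with } u_0\notin H_j^+.$$
Every chamber of $H_0^+$ is thus at distance more than $j$ from $u_0$. If $d(u_0,u)\leq j$, it follows that $H_0$ separates $u$ from $w$. As $H_0$ was arbitrary, $v\in[u,w]$.
\end{proof}

\subsection{The height function}
By Selberg's lemma, there is a homomorphism $\theta$ from $W$ onto a finite group $F$ with torsion-free kernel. The \textbf{colour} of the wall of a reflection $t$ is $\theta(t)$. Two distinct reflections of the same colour have a product of infinite order, so their walls are parallel. The walls of colour $f$ are therefore the edges of a tree $T_f$, as in \cite{DJ}. Each element of $W$ determines a vertex of $T_f$, and the distance in $T_f$ counts the separating walls of colour $f$.

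Let $\eta\in\Cc(X)$ be the limit of chambers $c_n$. For chambers $x,y$, set
$$\beta_\eta(x,y)=\lim_n\delta(x,c_n)\delta(y,c_n)^{-1}.$$
Suppose that $x\neq y$ share a panel $\sigma$ of type $s$. For large $n$, the product equals $s$ if $\eta(\sigma)\in\{x,y\}$, and $1$ otherwise. By connectedness, the limit exists for all $x,y$ and depends only on $\eta$. Moreover $\beta_\eta(x,z)=\beta_\eta(x,y)\beta_\eta(y,z)$.

\begin{definition}
A \textbf{marking} of $\eta$ is a map $\kappa$ from the set of chambers to $F$ such that $\kappa(y)=\kappa(x)\theta(\beta_\eta(x,y))$ for all $x,y$. The pair $m=(\eta,\kappa)$ is called a \textbf{marked point}.
\end{definition}

Every $\eta$ has exactly $|F|$ markings. The marked points form a compact metrisable space on which type-preserving automorphisms act.

Let $(e_f)$ be the standard basis of $\Z^F$. For chambers $x,c$, put
$$\mathbf n(x,c)=\sum_t e_{\kappa(x)\theta(t)\kappa(x)^{-1}},$$
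where $t$ runs over the reflections whose wall separates $1$ from $\delta(x,c)$. The \textbf{height} of $y$ relative to $x$ is
$$h_m(x,y)=\lim_n\big(\mathbf n(x,c_n)-\mathbf n(y,c_n)\big)\in\Z^F.$$
To see that this is well defined, let again $x\neq y$ share the $s$-panel $\sigma$, and let $n$ be large. If $\eta(\sigma)=y$, then $\delta(x,c_n)=s\delta(y,c_n)$ with lengths adding, and $\kappa(y)=\kappa(x)\theta(s)$. The difference is then $e_{\kappa(x)\theta(s)\kappa(x)^{-1}}$. If $\eta(\sigma)\notin\{x,y\}$, the difference is $0$.

It follows that $h_m$ is well defined and continuous in $m$, and that $h_{gm}(gx,gy)=h_m(x,y)$ for every type-preserving automorphism $g$. Writing $|\cdot|$ for the Euclidean norm, we also have
$$h_m(x,z)=h_m(x,y)+h_m(y,z)\qquad\text{and}\qquad|h_m(x,y)|\leq d(x,y).$$

\begin{proposition}\label{prop:control}
There is a constant $C_2$ with the following property. Let $m$ be a marked point, $L\geq1$ be an integer and $(x_0,\dots,x_j)$ be a gallery with $|h_m(x_0,x_i)|\leq L$ for all $i$. Then $d(x_0,x_j)\leq C_2L$.
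\end{proposition}

The second half of the proof is a quantitative form of the retraction argument of J.~Dymara and T.~Schick \cite{DS}.

\begin{proof}
Write $m=(\eta,\kappa)$, and let $\sigma_i$ be a panel containing $x_i$ and $x_{i+1}$. Choose a chamber $c$ such that $\proj_{\sigma_i}(c)=\eta(\sigma_i)=:y_i$ for all $i$. Pick $w\in W$ with $\theta(w)=\kappa(x_0)\theta(\delta(x_0,c))$, and set
$$\rho(x)=w\,\delta(x,c)^{-1},\qquad u_i=\rho(x_i).$$
Consecutive $u_i$ are equal or adjacent, and $\theta(u_i)=\kappa(x_i)$. Since $u_i^{-1}w=\delta(x_i,c)$, the $f$-coordinate of $\mathbf n(x_i,c)$ is the distance from $u_i$ to $w$ in $T_f$. By hypothesis, this distance stays within $L$ of its initial value.

Consider the geodesic of $T_f$ from $u_0$ to $w$. Let $a$ be its vertex at distance $L$ from $u_0$, or its endpoint if it is shorter than $L$. The path $(u_i)$ never crosses the edge leading from $a$ towards $w$. Hence $a$ lies between $u_i$ and $w$, at distance at most $2L$ from $u_i$. Summing over $f$, we get
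$$d(u_0,u_i)\leq\ell:=3|F|L\qquad\text{for all } i.$$

Let $B\subset W$ be the ball of radius $\ell+1$ around $u_0$. It contains every $\rho(x_i)$ and $\rho(y_i)$. By Proposition~\ref{prop:linear}, some $v$ with $d(u_0,v)\leq C_1(\ell+1)$ lies in $[u,w]$ for all $u\in B$. If $\rho(x)\in B$, lengths add in the factorisation $\delta(x,c)=(\rho(x)^{-1}v)(v^{-1}w)$. So there is a unique chamber $p(x)$ with
$$\delta(x,p(x))=\rho(x)^{-1}v\qquad\text{and}\qquad\delta(p(x),c)=v^{-1}w.$$
For $x\in\{x_i,x_{i+1}\}$, some minimal gallery from $x$ to $c$ passes through $y_i$ and then through $p(y_i)$. Uniqueness gives $p(x_i)=p(y_i)=p(x_{i+1})$. Therefore $p(x_0)=p(x_j)$, and
$$d(x_0,x_j)\leq d(u_0,v)+d(u_j,v)\leq2C_1(\ell+1)+\ell.\qedhere$$
\end{proof}

\subsection{From spherical residues to chambers}
Let $\mathscr D(X)\subset\Cr(X)\times\Cc(X)$ be the closure of the set of pairs $(R,c)$, where $c$ is a chamber of the spherical residue $R$.

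\begin{lemma}\label{lem:fibres}
The projection $\mathscr D(X)\to\Cr(X)$ is surjective and has finite fibres.
\end{lemma}

\begin{proof}
Surjectivity follows from compactness. Let $(\xi,\eta_1),\dots,(\xi,\eta_j)$ be distinct points of $\mathscr D(X)$, with $j\geq2$, and write $(\xi,\eta_i)=\lim_n(R^i_n,c^i_n)$. If $\sigma$ is a panel and $\xi(\sigma)$ is a chamber, then $\eta_i(\sigma)=\xi(\sigma)$ for all $i$. The $\eta_i$ are thus distinguished by a finite set $\Sigma$ of panels $\sigma$ with $\xi(\sigma)=\sigma$. By Theorem~\ref{thm:CL}, some spherical residue $R$ lies in $Q(\sigma,\xi)$ for all $\sigma\in\Sigma$.

Take $n$ large and set $b_i=\proj_R(c_n^i)$. For $\sigma\in\Sigma$, consider an apartment containing $c^i_n$ and $\eta_i(\sigma)=\proj_\sigma(c^i_n)$. Its wall through $\sigma$ contains $R^i_n$, because $\proj_\sigma(R_n^i)=\sigma$. By convexity, this wall also contains $R$. Hence $b_i$ and $c^i_n$ lie on the same side of it, and $\proj_\sigma(b_i)=\eta_i(\sigma)$.

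The chambers $b_1,\dots,b_j$ of $R$ are therefore distinct. Since spherical residues have boundedly many chambers, $j$ is bounded.
\end{proof}

\section{Borel asymptotic dimension}\label{sec:tools}

\subsection{Preliminaries}
A locally finite Borel graph has \textbf{Borel asymptotic dimension} less than $d$ if, for every $r$, there is a Borel equivalence relation whose classes have uniformly bounded diameter and such that every ball of radius $r$ meets at most $d$ classes.

\begin{theorem}[{\cite[Theorem 7.3]{CJMST}}]\label{thm:union}
Let $\cG_1\subset\cG_2\subset\cdots$ be locally finite Borel graphs on a standard Borel space, each of finite Borel asymptotic dimension. Then the connectedness relation of $\bigcup_n\cG_n$ is hyperfinite.
\end{theorem}

A Borel graph of degree less than $q$ has a Borel maximal independent set and a proper Borel colouring with $q$ colours \cite[\S4]{KST}.

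We also use two permanence properties of countable Borel equivalence relations \cite[Proposition~1.3]{JKL}. A relation that is Borel reducible to a hyperfinite one is hyperfinite. If $E\subset E'$, each $E'$-class is a finite union of $E$-classes, and $E$ is hyperfinite, then so is $E'$.

\begin{lemma}\label{lem:finite}
Let $\Gamma_0$ be a subgroup of finite index in a countable group $\Gamma$, and $Z$ be a standard Borel $\Gamma$-space. Let $p:Z'\to Z$ be a $\Gamma_0$-equivariant Borel surjection with finite fibres. If the $\Gamma_0$-action on $Z'$ is hyperfinite, then so is the $\Gamma$-action on $Z$.
\end{lemma}

\begin{proof}
The preimage of a $\Gamma$-orbit is a finite union of $\Gamma_0$-orbits. Hence the pull-back of the orbit relation of $\Gamma$ is hyperfinite. A Borel section of $p$ reduces the orbit relation to its pull-back.
\end{proof}

\subsection{Constructing nets locally}
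A \textbf{$q$-configuration} is a finite family of points of $\R^k$ carrying pairwise distinct labels from $\{1,\dots,q\}$. Two of them may have the same position. The next lemma combines the colour reduction of R.~Cole and U.~Vishkin \cite{CV} with the multi-scale procedure of \cite{KMW}.

\begin{lemma}\label{lem:net}
There is a constant $b=b(k)$ with the following property. For all $R>0$ and $q\geq16$, there is a Borel rule, commuting with translations, which selects in each $q$-configuration $\omega$ a subfamily $\mathcal N(\omega)$ such that:
\begin{enumerate}[(i)]
\item distinct points of $\mathcal N(\omega)$ are more than $R$ apart;
\item every point of $\omega$ is within $2R$ of $\mathcal N(\omega)$;
\item whether a point belongs to $\mathcal N(\omega)$ depends only on the part of $\omega$ within distance $R(b\log\log q)^b$ of it.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta=5^k$, and consider first a graph of degree at most $\Delta$ with a proper $q$-colouring. Write the colours in binary. For each neighbour $p'$ of a vertex $p$, record the first position at which the colours of $p$ and $p'$ differ, together with the digit of $p$ in that position. The set of these records is the new colour of $p$. The new colouring is proper: the records of $p$ only involve digits of $p$, whereas each neighbour has a record contradicting one of them. It uses at most $(2\lceil\log_2q\rceil+1)^\Delta$ colours.

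Two such steps leave $q'=O((\log\log q)^\Delta)$ colours. Now go through these colours in order, selecting every vertex of the current colour that has no selected neighbour. This gives a maximal independent set. Membership in it depends only on the labelled ball of radius $q'+3$ in the graph.

Given $\omega$, keep only the least label at each position. Put $R_j=2^{-j}R$. Choose $j_0$ such that the remaining points are more than $R_{j_0}$ apart, and call this family $\mathcal N_{j_0}$. For $0\leq j<j_0$, join two points of $\mathcal N_{j+1}$ if their distance is at most $R_j$. This graph has degree at most $\Delta$, since $\mathcal N_{j+1}$ is $R_j/2$-separated. Let $\mathcal N_j$ be the maximal independent set obtained as above from the original labels, and set $\mathcal N(\omega)=\mathcal N_0$.

Increasing $j_0$ changes nothing, because isolated vertices are always selected. Assertion (i) is clear, and (ii) holds since $\sum_jR_j=2R$. For the same reason, membership in $\mathcal N_0$ is determined within distance $2R(q'+3)$.
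\end{proof}

\section{A criterion for hyperfiniteness}\label{sec:criterion}

\subsection{Gauges}
Let $\Gamma$ be a countable group with a Borel action on a standard Borel space $Z$. We write $z\gamma=\gamma^{-1}z$. Let $h:Z\times\Gamma\to\R^k$ be a Borel \textbf{cocycle}, so that $h(z,\gamma\gamma')=h(z,\gamma)+h(z\gamma,\gamma')$.

Given Borel functions $\nu_L:Z\times\Gamma\to[0,\infty]$ for $L\in\N$, set
\begin{align*}
B_L(z,s)&=\{\gamma\in\Gamma\;|\;|h(z,\gamma)|\leq L,\ \nu_L(z,\gamma)\leq s\},\\
P_L(z,s)&=\{\alpha\in\Gamma\;|\;\alpha B_L(z\alpha,3s)\cap B_L(z,3s)\neq\varnothing\}.
\end{align*}
One should think of $\nu_L$ as a length transverse to the height, measured in a slab of thickness~$L$.

\begin{definition}
The family $(\nu_L)$ is a \textbf{gauge of degree $D\in\N$} for $h$ if $\nu_L(z,1)=0$ and the following hold for all sufficiently large $L$, all $z\in Z$ and all $s\geq1$.
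\begin{enumerate}[(G1)]
\item For every finite set $\Lambda\subset\Gamma$ there are constants $c=c(\Lambda)$ and $\lambda=\lambda(\Lambda,L)$ such that, for $g\in\Lambda$, we have $|h(z,g)|\leq c$ and
$$\nu_L(z,\gamma g)\leq\nu_L(z,\gamma)+\lambda\qquad\text{whenever }|h(z,\gamma)|\leq L-c.$$
\item There is a constant $C_L$, depending only on $L$, such that $|B_L(z,s)|\leq C_Ls^D$.
\item The set $P_L(z,s)$ can be partitioned into at most $\exp(L^D)$ pieces so that, for $\alpha,\alpha'$ in the same piece,
$$|h(z\alpha,\alpha^{-1}\alpha')|\leq1\qquad\text{and}\qquad\nu_L(z\alpha,\alpha^{-1}\alpha')\leq s.$$
\end{enumerate}
\end{definition}

It is essential that the bound in (G3) does not depend on $s$.

\begin{theorem}\label{thm:criterion}
If some Borel cocycle $h:Z\times\Gamma\to\R^k$ admits a gauge, then the orbit equivalence relation of $\Gamma$ on $Z$ is hyperfinite.
\end{theorem}

The proof occupies the rest of this section.

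\subsection{Dealing with stabilisers}
The map $h(z,\cdot)$ is a homomorphism on the stabiliser $\Gamma_z$. Let $V(z)$ be the linear span of its image. The cocycle identity shows that $V(z)$ is constant on orbits. Write $h=h'+h''$, with $h''(z,\gamma)\in V(z)$ and $h'(z,\gamma)\perp V(z)$. Both summands are Borel cocycles. The first depends only on $z$ and $z\gamma$, and we denote it by $\bar h(z,z\gamma)$.

Let $\Lambda_1\subset\Lambda_2\subset\cdots$ be finite symmetric sets containing $1$ and covering $\Gamma$. Let $Z_n$ be the set of those $z$ for which there are $g_1,\dots,g_j\in\Lambda_n\cap\Gamma_z$ such that the vectors $h(z,g_i)$ form a basis of $V(z)$ in which every $u\in V(z)$ has coordinates bounded by $n|u|$. The sets $Z_n$ are Borel, increase with $n$ and cover $Z$.

Let $\cG_n$ be the graph on $Z$ which joins distinct points $z,zg\in Z_n$ when $g\in\Lambda_n$. These graphs increase, and their union generates the orbit relation. In view of Theorem~\ref{thm:union}, it is enough to prove the following.

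\begin{proposition}\label{prop:asdim}
Each graph $\cG_n$ has Borel asymptotic dimension less than $2^D7^k$.
\end{proposition}

We fix $n$ and an integer $r\geq1$. Two points of $Z_n$ are called \textbf{close} if their distance in $\cG_n$ is at most $r$. Put $a=1+k\,c(\Lambda_n)$, and say that $\gamma$ is \textbf{reduced} at $x$ if $|h''(x,\gamma)|\leq a$.

\begin{lemma}\label{lem:reduced}
There is a finite set $\Lambda\subset\Gamma$ with the following property. If $y,y'\in Z_n$ are close, and $y=x\gamma$ with $\gamma$ reduced at $x$, then $y'=x\gamma g$ for some $g\in\Lambda$ such that $\gamma g$ is reduced at $x$.
\end{lemma}

\begin{proof}
Write $y'=yg_0$ with $g_0\in\Lambda_n^r$. The vector $u=h''(x,\gamma g_0)$ has norm at most $a+r\,c(\Lambda_n)$. Let $g_1,\dots,g_j$ witness that $y'\in Z_n$, and round the coordinates of $u$ in the basis $(h(y',g_i))$ to integers $m_i$. These integers are bounded in terms of $n$ and $r$. The element $g=g_0g_1^{-m_1}\cdots g_j^{-m_j}$ therefore lies in a fixed power $\Lambda$ of $\Lambda_n$. Moreover $x\gamma g=y'$, and $h''(x,\gamma g)=u-\sum_im_ih(y',g_i)$ has norm at most $a$.
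\end{proof}

Set $c=c(\Lambda)$ and $R=c+1$. Taking $x=y$ and $\gamma=1$, we see that $|\bar h(y,y')|\leq c$ for close points. Next choose $L$ so large that the gauge conditions apply and that, with $q=\lfloor\exp(L^D)\rfloor\geq16$,
\begin{equation}\label{eq:L}
a+c\leq L/4\qquad\text{and}\qquad3R+R(b\log\log q)^b\leq L/4.
\end{equation}
This is possible because $\log\log q\leq D\log L$. (We may assume $D\geq1$.) Put $\lambda=\lambda(\Lambda,L)$. The last parameter is an integer $s\geq\max(1,\lambda)$, to be chosen in Lemma~\ref{lem:position}. None of the preceding constants depends on it.

\subsection{Centres}
Let $x,y\in Z_n$. If they lie in the same orbit and $|\bar h(x,y)|\leq L/2$, put
$$\varphi_x(y)=\inf\{\nu_L(x,\gamma)\;|\;x\gamma=y,\ \gamma\text{ reduced at }x\}.$$
In all other cases put $\varphi_x(y)=\infty$. The elements $\gamma$ occurring here satisfy $|h(x,\gamma)|\leq L/2+a\leq L-c$. By (G2) a finite infimum is attained, so that
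\begin{equation}\label{eq:ball}
\varphi_x(y)\leq t\quad\Longrightarrow\quad y\in xB_L(x,t).
\end{equation}
Lemma~\ref{lem:reduced} and (G1) show that
\begin{equation}\label{eq:lip}
\varphi_x(y')\leq\varphi_x(y)+\lambda\qquad\text{if $y,y'$ are close and }|\bar h(x,y')|\leq L/2.
\end{equation}

Say that distinct points $x,x'\in Z_n$ \textbf{conflict} if $\varphi_x(x')\leq s$, $\varphi_{x'}(x)\leq s$ and $|\bar h(x,x')|\leq1$. By \eqref{eq:ball} and (G2), this defines a Borel graph of bounded degree. Let $\cC\subset Z_n$ be a Borel maximal independent set; its elements are called \textbf{centres}. By maximality, and since $\varphi_y(y)=0$,
\begin{equation}\label{eq:cover}
\text{every $y\in Z_n$ has a centre $x$ with $\varphi_x(y)\leq s$ and $|\bar h(x,y)|\leq1$.}
\end{equation}
Two centres $x,x'$ are \textbf{linked} if some $y$ satisfies $\varphi_x(y)\leq3s$ and $\varphi_{x'}(y)\leq3s$.

\begin{lemma}\label{lem:linked}
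Every centre is linked to at most $q$ centres, itself included.
\end{lemma}

\begin{proof}
If $x'$ is linked to $x$, then \eqref{eq:ball} gives $x\gamma=x'\gamma'$ with $\gamma\in B_L(x,3s)$ and $\gamma'\in B_L(x',3s)$. Hence $x'=x\alpha$ with $\alpha=\gamma\gamma'^{-1}\in P_L(x,s)$.

Suppose that $x\alpha$ and $x\alpha'$ are centres, with $\alpha,\alpha'$ in the same piece of (G3). As $a\geq1$, the element $\alpha^{-1}\alpha'$ is reduced at $x\alpha$, and its inverse is reduced at $x\alpha'$. So the two centres conflict unless they are equal. Each piece thus accounts for at most one centre.
\end{proof}

We may therefore fix a Borel colouring of $\cC$ by $\{1,\dots,q\}$ in which distinct linked centres have distinct colours.

\subsection{General position}
We now assign radii to the centres so that no point is near many of the corresponding spheres. This is a coarse analogue of the general position arguments used for covers of flow spaces in \cite{BLR}. It is proved by the method of conditional expectations of Erd\H{o}s and Selfridge.

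\begin{lemma}\label{lem:position}
If $s$ is large enough, there is a Borel map $t:\cC\to\{s+1,\dots,2s\}$ such that, for every $y\in Z_n$, at most $D$ centres $x$ satisfy $|\varphi_x(y)-t(x)|\leq\lambda$.
\end{lemma}

\begin{proof}
Centres satisfying this inequality for the same $y$ are pairwise linked, since $\lambda\leq s$. Let $I$ be a set of $D+1$ pairwise linked centres. Give $\{s+1,\dots,2s\}^I$ the uniform probability, and let $A_I$ be the event that some $y\in Z_n$ satisfies the inequality for all $x\in I$. By \eqref{eq:ball} and (G2), at most $C_L(3s)^D$ points $y$ can do so. Each of them allows at most $2\lambda+1$ values of each radius. Hence
$$\mathbb P(A_I)\leq p:=C_L3^D(2\lambda+1)^{D+1}/s.$$
By Lemma~\ref{lem:linked}, each centre belongs to at most $q^D$ such sets $I$. Choose $s$ so that $(q^D+1)^{D+1}p<1$.

We fix the radii in $q$ steps, one colour at a time. Each set $I$ has at most one element of the current colour. Let $x$ be a centre of that colour and $I\ni x$. The probability of $A_I$, conditioned on the radii already fixed, is the average over $t(x)$ of the next conditional probability. By Markov's inequality, the proportion of values $t(x)$ which multiply it by more than $q^D+1$ is at most $1/(q^D+1)$. So some value has this effect on none of the sets $I\ni x$. We take the least one, which is a Borel choice.

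The conditional probability of $A_I$ changes at most $D+1$ times. At the end it is at most $(q^D+1)^{D+1}p<1$. Since it is then either $0$ or $1$, none of the events $A_I$ occurs.
\end{proof}

\subsection{Bounding the dimension}

\begin{proof}[Proof of Proposition~\ref{prop:asdim} and Theorem~\ref{thm:criterion}]
For $y\in Z_n$, set
$$\omega(y)=\{x\in\cC\;|\;\varphi_x(y)\leq t(x)\}.$$
These centres are pairwise linked, so their colours are distinct. Placing $x$ at $\bar h(y,x)\in\R^k$ and labelling it by its colour turns $\omega(y)$ into a $q$-configuration. By \eqref{eq:cover}, it has a point within distance $1$ of the origin. Let $\Psi(y)$ be the centre in $\mathcal N(\omega(y))$ nearest to the origin, ties being broken by colour. The map $\Psi$ is Borel, and
$$|\bar h(y,\Psi(y))|\leq2R+1.$$
By \eqref{eq:ball}, each fibre of $\Psi$ has at most $C_L(2s)^D$ elements.

We claim that $\Psi$ takes at most $2^D7^k$ values on the points $y'$ close to a given $y$. As the rule $\mathcal N$ commutes with translations, we may place every $x\in\omega(y')$ at $\bar h(y,x)$ rather than at $\bar h(y',x)$. Let
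$$\omega^\circ(y')=\{x\in\omega(y')\;|\;|\bar h(y,x)|\leq L/4\}.$$
Let $x$ be a centre in the orbit of $y$ with $|\bar h(y,x)|\leq L/4$. By \eqref{eq:L}, the inequality \eqref{eq:lip} applies both to $(y,y')$ and to $(y',y)$. Thus $x\in\omega^\circ(y')$ if $\varphi_x(y)<t(x)-\lambda$, and $x\notin\omega^\circ(y')$ if $\varphi_x(y)>t(x)+\lambda$. By Lemma~\ref{lem:position}, at most $D$ centres are in neither case. So there are at most $2^D$ possibilities for $\omega^\circ(y')$.

Now $|\bar h(y,\Psi(y'))|\leq c+2R+1=3R$. By \eqref{eq:L} and Lemma~\ref{lem:net}(iii), the part of $\mathcal N(\omega(y'))$ in the ball of radius $3R$ is determined by $\omega^\circ(y')$. Being $R$-separated, it has at most $7^k$ elements. This proves the claim.

Finally, declare two points of $Z_n$ equivalent if they are joined, inside one fibre of $\Psi$, by a chain whose steps have length at most $2r$ in $\cG_n$. Points outside $Z_n$ are isolated in $\cG_n$ and form singleton classes. This relation is Borel. Its classes have bounded diameter, since the fibres have bounded cardinality. A ball of radius $r$ meets at most one class in each fibre, hence at most $2^D7^k$ classes in all.
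\end{proof}

\begin{remark}
If the action is free, then $Z_n=Z$. In that case we have shown that the Schreier graphs of all finitely generated subgroups of $\Gamma$ have Borel asymptotic dimension less than $2^D7^k$.
\end{remark}

\section{Boundary actions}\label{sec:boundary}

\subsection{Horospherical coordinates}
Let $G=\Isom(M)^\circ=NAK$ be an Iwasawa decomposition, where $K$ is the stabiliser of $o_M\in M$. Let $K_0$ be the centraliser of $A$ in $K$, so that $P=K_0AN$. Give $N$ a left-invariant Riemannian distance $d_N$ that is invariant under conjugation by $K_0$. We need two standard facts.

First, conjugation by $a\in A$ is $e^{c_0|\log a|}$-Lipschitz on $N$, for some constant $c_0$. Second, the volume of balls in the nilpotent group $N$ is comparable to a power of the radius, both for small and for large radii \cite{Gui}. Hence there are constants $C_0$ and $D\geq2$ such that, for $t\geq t'>0$,
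\begin{equation}\label{eq:doubling}
\text{a ball of radius $t$ in $N$ is covered by $C_0(t/t')^D$ sets of diameter at most $t'$.}
\end{equation}

Let $\zeta\in G/P$ and $y\in M$. Choose $g\in G$ with $gP=\zeta$ and $go_M=y$; it is unique up to right multiplication by $K_0$. Every $y'\in M$ can be written uniquely as $gn'a'o_M$ with $n'\in N$ and $a'\in A$. We set
$$h_\zeta(y,y')=\log a'\qquad\text{and}\qquad\tau_\zeta(y,y')=d_N(1,n').$$
These functions of $(\zeta,y,y')$ are well defined, continuous and $G$-invariant. A bound on $|h_\zeta(y,y')|$ and $\tau_\zeta(y,y')$ gives a bound on the distance from $y$ to $y'$.

If moreover $y''=gn''a''o_M$, then
$$(gn'a')^{-1}y''=(a'^{-1}n'^{-1}n''a')(a'^{-1}a'')o_M.$$
Therefore $h_\zeta(y,y'')=h_\zeta(y,y')+h_\zeta(y',y'')$, and
\begin{equation}\label{eq:tau}
e^{-c_0|h_\zeta(y,y')|}\,d_N(n',n'')\leq\tau_\zeta(y',y'')\leq e^{c_0|h_\zeta(y,y')|}\,d_N(n',n'').
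\end{equation}

\subsection{The gauge of a boundary action}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $Z$ be a standard Borel $\Gamma$-space with an equivariant Borel map to $\bF M\times\Cr(X)$. A finite index subgroup of $\Gamma$ acts on $M$ through $G$ and preserves types in $X$. Let $Z'$ be the space of triples $(z,\eta,\kappa)$, where $z\in Z$ has image $\xi$ in $\Cr(X)$, the pair $(\xi,\eta)$ lies in $\mathscr D(X)$, and $\kappa$ is a marking of $\eta$. By Lemma~\ref{lem:fibres}, the map $Z'\to Z$ is onto and has finite fibres. By Lemma~\ref{lem:finite}, we may replace $\Gamma$ by that subgroup and $Z$ by $Z'$.

Thus every $z\in Z$ now determines a point $\zeta(z)\in G/P$ and a marked point $m(z)$, in a Borel and equivariant way. Fix a chamber $o_X$ and define
$$h(z,\gamma)=\big(h_{\zeta(z)}(o_M,\gamma o_M),\ h_{m(z)}(o_X,\gamma o_X)\big).$$
This is a Borel cocycle with values in a Euclidean space. Put
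$$\nu_L(z,\gamma)=\tau_{\zeta(z)}(o_M,\gamma o_M)$$
if some gallery from $o_X$ to $\gamma o_X$ consists of chambers $x$ with $|h_{m(z)}(o_X,x)|\leq L$. Otherwise put $\nu_L(z,\gamma)=\infty$. By Theorem~\ref{thm:criterion}, it suffices to show that this is a gauge.

Clearly $\nu_L(z,1)=0$. By Proposition~\ref{prop:control},
\begin{equation}\label{eq:near}
\nu_L(z,\gamma)<\infty\quad\Longrightarrow\quad d(o_X,\gamma o_X)\leq C_2L.
\end{equation}
Fix $z$, and let $n(\gamma)\in N$ be the first coordinate of $\gamma o_M$ with respect to $(\zeta(z),o_M)$.

\medskip\noindent
(G1) Let $\Lambda$ be finite. As $G/P$ is compact, there is a constant $c$ bounding $|h(z,g)|$, $\tau_{\zeta(z)}(o_M,go_M)$ and $d(o_X,go_X)$ for all $z\in Z$ and $g\in\Lambda$. Suppose that $|h(z,\gamma)|\leq L-c$ and $\nu_L(z,\gamma)<\infty$. Extend a gallery witnessing the latter by a minimal gallery from $\gamma o_X$ to $\gamma go_X$. Its heights remain bounded by $L$. By \eqref{eq:tau}, we have $d_N(n(\gamma),n(\gamma g))\leq ce^{c_0L}$. So we may take $\lambda=ce^{c_0L}$.

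\medskip\noindent
(G2) By \eqref{eq:doubling}, the set $B_L(z,s)$ splits into at most $C_0s^D$ parts, on each of which $n(\gamma)$ varies by at most $1$. Let $\gamma,\gamma'$ lie in the same part. By \eqref{eq:tau} and \eqref{eq:near}, the element $\gamma^{-1}\gamma'$ moves $(o_M,o_X)$ by an amount bounded in terms of $L$. Since the action is proper, the size of each part is bounded in terms of $L$.

\medskip\noindent
(G3) Let $\alpha\in P_L(z,s)$, and write $\alpha\gamma'=\gamma$ with $\gamma\in B_L(z,3s)$ and $\gamma'\in B_L(z\alpha,3s)$. The cocycle identity, \eqref{eq:near} and \eqref{eq:tau} give respectively
$$|h(z,\alpha)|\leq2L,\qquad d(o_X,\alpha o_X)\leq2C_2L,\qquad d_N(1,n(\alpha))\leq6se^{2c_0L}.$$
Partition $P_L(z,s)$ so that, on each piece:
\begin{itemize}
\item the chamber $\alpha o_X$ is constant;
\item the vector $h_{\zeta(z)}(o_M,\alpha o_M)$ varies by at most $1$;
\item the element $n(\alpha)$ varies by at most $se^{-2c_0L}$.
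\end{itemize}
The chamber graph has bounded degree. Together with \eqref{eq:doubling}, this shows that $e^{CL}$ pieces suffice, where $C$ is independent of $z$, $s$ and $L$. This is at most $\exp(L^D)$ for large $L$.

If $\alpha,\alpha'$ lie in the same piece, then $\alpha^{-1}\alpha'$ fixes $o_X$. Hence $|h(z\alpha,\alpha^{-1}\alpha')|\leq1$, and \eqref{eq:tau} yields
$$\nu_L(z\alpha,\alpha^{-1}\alpha')=\tau_{\zeta(z)}(\alpha o_M,\alpha'o_M)\leq s.\qedhere$$
\end{proof}

\subsection{Semisimple groups and other examples}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $M$ be the product of the symmetric spaces of the Archimedean factors, and $X$ be the product of the Bruhat--Tits buildings of the others. Then $X$ has bounded thickness and $G$ acts properly on $M\times X$.

The Archimedean part of $G/P$ is $\bF M$. The non-Archimedean part of $P$ stabilises the germ of a Euclidean sector of $X$. Chambers in that sector whose distance to each of its walls tends to infinity converge in $\Cc(X)$. The limit depends only on the germ, because any chamber lies in an apartment together with a subsector. So $P$ fixes a point of $\bF M\times\Cr(X)$. The orbit map of that point is a continuous equivariant map from $G/P$, and Theorem~\ref{thm:A} applies.
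\end{proof}

The same proof covers every Borel $\Gamma$-space with an equivariant Borel map to $G/P$.

\begin{example}
A minimal Kac--Moody group over a finite field acts properly on the product of its twin buildings $X_+$ and $X_-$. Hence each of its subgroups acts hyperfinitely on $\Cr(X_+)\times\Cr(X_-)$.
\end{example}

\begin{remark}
Theorem~\ref{thm:A} fails for the visual boundary, and Theorem~\ref{thm:B} fails for non-minimal parabolic subgroups. Indeed, the action of $\SL_3(\Z)$ on the real projective plane is essentially free for the Lebesgue measure. It is not amenable, since the stabiliser of a point in $\SL_3(\R)$ is not amenable (see \cite[\S4.3]{Zim}). So it is not hyperfinite.
\end{remark}

\appendix
\section{Amenable linear groups}

For an amenable group, the boundary point can be kept fixed and the height becomes a homomorphism. The criterion then applies to all Borel actions.

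\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\Gamma<\GL_n(k)$ be finitely generated and amenable, and let $Z$ be a standard Borel $\Gamma$-space. By the Tits alternative \cite{Tits}, $\Gamma$ is virtually solvable. By the Lie--Kolchin theorem and Lemma~\ref{lem:finite}, we may assume, after enlarging $k$ algebraically, that $\Gamma$ is upper triangular. We may also assume that its image in the diagonal group is free Abelian. Let $h:\Gamma\to\Z^d$ be the diagonal part.

Suppose first that $k$ is algebraic over $\mathbb Q$. Then $\Gamma$ embeds, as a triangular group, in $\SL_{n+1}$ of a ring of $\Sigma$-integers of a number field $k'$, for some finite set of places $\Sigma$ containing the Archimedean ones. It is discrete in $G=\prod_{v\in\Sigma}\SL_{n+1}(k'_v)$ and fixes a point of $G/P$. The constant map $Z\to G/P$ is equivariant, and Theorem~\ref{thm:B}, in the form noted after its proof, gives the result.

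Suppose now that $k$ has characteristic $p>0$. Fix a finite symmetric generating set. Let $\Omega_L$ be the set of products $g_1\cdots g_j$ of generators such that $|h(g_1\cdots g_i)|\leq L$ for all $i$.

Expand an entry of such a product. It is a sum of monomials, each consisting of at most $n-1$ off-diagonal entries of generators and at most $n$ diagonal entries of subwords $g_i\cdots g_{i'}$. The diagonal of a subword is determined by its image under $h$, which has norm at most $2L$. So the number of possible monomials is bounded by a polynomial in $L$. All entries lie in the $\mathbb F_p$-span of these monomials. Hence there is $D$ such that $|\Omega_L|^2\leq\exp(L^D)$ for large $L$.

Put $h(z,\gamma)=h(\gamma)$. Let $\nu_L(z,\gamma)$ be $0$ if $\gamma\in\Omega_L$ and $\infty$ otherwise. Condition (G1) holds with $\lambda=0$, and (G2) holds with $C_L=|\Omega_L|$. For (G3), split $P_L(z,s)\subset\Omega_L\Omega_L^{-1}$ into singletons. Theorem~\ref{thm:criterion} completes the proof.
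\end{proof}

\end{document}
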